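\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{\bf On a class of noetherian algebras\\ of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Finitely generated noetherian algebras of intermediate growth are constructed
over every countable field, in particular over $\QQ$, over $\overline{\QQ}$
and over the finite fields. They are rings of differential operators with
coefficients in infinite dimensional Clifford division algebras. Their growth
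can be prescribed: for each real $\alpha$ with $1/2\le\alpha<1$ one obtains a
simple noetherian domain of growth $\exp(n^\alpha)$. For $\alpha\le 2/3$ it
can be taken to be a principal ideal domain with three generators. Principal
ideal domains of oscillating growth arise in the same way. The exponent $1/2$
is shown to be the smallest possible for algebras of this type.
\end{abstract}

\section{Introduction}

Let $A$ be an algebra over a field $k$ generated by a finite dimensional
subspace $V\ni1$, and let $\gamma(n)=\dim_kV^n$. The algebra has intermediate
growth if $\gamma$ grows faster than every polynomial and slower than every
exponential function (see \cite{KL} for the background). The growth functions
of arbitrary algebras were characterized by Bell and Zelmanov \cite{BZ}.
Domains of intermediate growth were found by Smith \cite{Sm} among the
enveloping algebras of infinite dimensional Lie algebras. This source provides
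many growth types, since the growth of a Lie algebra can be prescribed in the
polynomial range \cite{Gr}.

It is much harder to combine intermediate growth with the noetherian property.
In characteristic zero the enveloping algebra of the Witt algebra is not
noetherian, and the same is conjectured for all infinite dimensional Lie
algebras \cite{SW}. Group algebras of polycyclic groups are noetherian, but
their growth is polynomial or exponential \cite{W}. Connected graded
noetherian algebras have subexponential growth \cite{SZ}, and in all known
cases the growth is polynomial. The only example we know is the algebra of
Resco and Small \cite{RS}. It is the Ore extension of the field
$k_0(t_1,t_2,\ldots)$ of characteristic $p$ by the derivation
$t_i\mapsto t_{i+1}$, regarded as an algebra over $k=k_0(t_1^p,t_2^p,\ldots)$.
Its growth is $\exp(\sqrt n)$. The example rests on an infinite purely
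inseparable extension of $k$. It thus leaves open whether finitely generated
noetherian algebras of intermediate growth exist in characteristic zero, or
over any perfect field, and which growth types they can have.

We prove that such algebras exist over every countable field, and that over
each of these fields they realize a continuum of growth types, including
$\exp(n^\alpha)$ for all $1/2\le\alpha<1$. We also obtain examples over some
uncountable fields, such as $\CC(t_1,t_2,\ldots)$. The method does not apply
over $\CC$ itself, and it says nothing about connected graded algebras.

Several ingredients are borrowed. The use of an Ore extension by a shift
derivation comes from \cite{RS}. We replace the inseparable field by a locally
finite dimensional division algebra of the kind introduced by K\"othe
\cite{K}. The idea that commutators of finitely many generators can produce a
prescribed countable set of central elements goes back to P.~Hall \cite{H}.
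Irving \cite{I} used it to construct finitely generated simple Ore domains
with large centres. The growth is estimated by counting partitions, as in
\cite{Sm}. What we add is a shift invariant quadratic form in which the
diagonal coefficients force the Clifford algebra to be a division ring, while
a second family of coefficients remains almost arbitrary. This second family
is used both to generate the coefficient field and to adjust the growth.

Section 2 defines the algebras by generators and relations and shows that for
generic data they are simple noetherian domains. In Section 3 we choose the
data and compute the growth; this gives our main result, Theorem \ref{main}.
Section 4 contains a lower bound for the growth of all algebras of this type
and explains the restriction on the ground field.

\section{The presentation of the algebras $D$ and $A$}

Fix an integer $r\ge1$ and let $\NN=\{0,1,2,\ldots\}$. The letters $a,b,c,s$
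denote elements of $\NN^r$, and $e_1,\ldots,e_r$ is the standard basis. We put
$|a|=\sum a_i$ and $\binom ac=\prod\binom{a_i}{c_i}$, and write $c\le a$ if
$c_i\le a_i$ for all $i$. Let $\prec$ be the total order on $\NN^r$ that
compares first $|a|$ and then the coordinates lexicographically. It is
compatible with addition, and each element has finitely many predecessors.
Noetherian will always mean left and right noetherian.

Let $F\supset k$ be a field with commuting $k$-linear derivations
$\delta_1,\ldots,\delta_r$, and put
$\delta^a=\delta_1^{a_1}\cdots\delta_r^{a_r}$. Suppose that we are given three
families of elements
\begin{equation}\label{data}
\lambda_a,\ \mu_a,\ \beta_a\in F\quad(a\in\NN^r),\qquad
\delta_i(\lambda_a)=\delta_i(\mu_a)=0 .
\end{equation}
We agree that $\lambda_{a/2}=\mu_{a/2}=0$ if $a\notin2\NN^r$, and we write
$[u,u']_+=uu'+u'u$.

\begin{de}
The algebra $D$ is the associative $F$-algebra with generators $v_a,w_a$,
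$a\in\NN^r$, and relations
\begin{gather}
v_a^2=(-1)^{|a|}\lambda_a,\qquad
[v_a,v_b]_+=2(-1)^{|a|}\lambda_{(a+b)/2},\label{r1}\\
w_a^2=(-1)^{|a|}\mu_a,\qquad
[w_a,w_b]_+=2(-1)^{|a|}\mu_{(a+b)/2},\label{r2}\\
[v_a,w_b]_+=\sum_{c\le a}(-1)^{|c|}\binom ac\,\delta^{a-c}(\beta_{b+c}).
\label{r3}
\end{gather}
\end{de}

The anticommutators in (\ref{r1}) and (\ref{r2}) are symmetric in $a,b$,
because $a+b\in2\NN^r$ implies $|a|\equiv|b|\pmod 2$. For $a=b$ they agree
with the formulas for the squares. Hence $D$ is the Clifford algebra of a
quadratic form over $F$. Arrange the generators in a sequence
$u_1,u_2,\ldots$ by increasing index with respect to $\prec$, with $v_a$
placed just before $w_a$. By the basis theorem for Clifford algebras, which
holds in any characteristic and any dimension \cite[\S9]{Bou}, the products
\begin{equation}\label{basis}
u_{j_1}u_{j_2}\cdots u_{j_m},\qquad j_1<j_2<\cdots<j_m,\quad m\ge0,
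\end{equation}
form a basis of $D$ over $F$.

\begin{lem}\label{der}
The derivations $\delta_i$ of $F$ extend to commuting derivations of $D$ such
that
\begin{equation}\label{shift}
\delta_i(v_a)=v_{a+e_i},\qquad \delta_i(w_a)=w_{a+e_i}.
\end{equation}
\end{lem}
{\it Proof.} Formulas (\ref{shift}) define commuting derivations of the free
$F$-algebra on the $v_a,w_a$. We check that they preserve the ideal of
relations. In $D$ we have
\[
[v_a,v_{a+e_i}]_+=0,\qquad
[v_{a+e_i},v_b]_++[v_a,v_{b+e_i}]_+=0 .
\]
The first equality holds since $2a+e_i\notin2\NN^r$. In the second, the two
terms are opposite multiples of $\lambda_{(a+b+e_i)/2}$. As
$\delta_i(\lambda_c)=0$, these equalities are the derivatives of (\ref{r1}).
The same applies to (\ref{r2}).

Let $S_i$ act on families $\beta=(\beta_b)$ by $(S_i\beta)_b=\beta_{b+e_i}$,
and let $\delta_i$ act termwise. These operators commute, and the right hand
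side of (\ref{r3}) is $g_{a,b}=((\delta-S)^a\beta)_b$. Therefore
$g_{a+e_i,b}+g_{a,b+e_i}=\delta_i(g_{a,b})$, which is the derivative of
(\ref{r3}). \eop

Thus we can form the ring of differential operators
\begin{equation}\label{A}
A=D[x_1,\ldots,x_r;\delta_1,\ldots,\delta_r]=\bigoplus_{a\in\NN^r}Dx^a,
\end{equation}
where $x_ix_j=x_jx_i$ and $x_id-dx_i=\delta_i(d)$ for $d\in D$. It is an
algebra over $k$.

We call the data (\ref{data}) {\it generic} if there is a subfield
$K\subset F$, stable under all $\delta_i$, such that the elements
$\lambda_a,\mu_a$ are algebraically independent over $K$, they generate the
field $F$ over $K$, and
\begin{equation}\label{gen}
\beta_s\in K(\lambda_c,\mu_c:\ 2|c|<|s|)\qquad\text{for all }s\in\NN^r .
\end{equation}

\begin{prop}\label{noeth}
For generic data, $D$ is a division ring and $A$ is a simple noetherian
domain. If $r=1$, all left ideals and all right ideals of $A$ are principal.
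\end{prop}
{\it Proof.} Put $t_j=u_j^2$ and $E_j=K(t_1,\ldots,t_j)$, with $E_0=K$. Up to
sign the $t_j$ are the elements $\lambda_a,\mu_a$. So $t_j$ is transcendental
over $E_{j-1}$, and $F=\bigcup E_j$. We claim that
\begin{equation}\label{tri}
[u_i,u_j]_+\in E_{j-1}\qquad\text{for }i<j .
\end{equation}
Let $u_j$ have index $a$ and $u_i$ have index $b$. If both are of type $v$ or
both are of type $w$, then $b\prec a$. Hence $(a+b)/2\prec a$ whenever
$a+b\in2\NN^r$, and (\ref{tri}) follows. If they are of different types, the
anticommutator is an integer combination of derivatives of elements $\beta_s$
with $|s|\le|a|+|b|\le2|a|$. By (\ref{gen}) these $\beta_s$ lie in
$K(\lambda_c,\mu_c:|c|<|a|)$. This field is stable under the derivations and
is contained in $E_{j-1}$, so the claim is proved.

Let $D_j$ be the $E_j$-span of those products (\ref{basis}) which involve only
$u_1,\ldots,u_j$. By (\ref{tri}) it is a subring of $D$, and $D=\bigcup D_j$.
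We show by induction that $D_j$ is a division ring, starting from $D_0=K$.
Let $d\mapsto\bar d$ be the $E_{j-1}$-linear automorphism of $D_{j-1}$ that
changes the sign of every generator. By (\ref{tri}),
\begin{equation}\label{ore}
u_jd-\bar d\,u_j\in D_{j-1}\qquad\text{for all }d\in D_{j-1}.
\end{equation}
Hence $R=\sum_{m\ge0}D_{j-1}u_j^m$ is a ring. The powers of $u_j$ are left
linearly independent over $D_{j-1}$, because the products (\ref{basis}) are
independent over $F$ and $u_j^2$ is transcendental over $E_{j-1}$. If two
elements of $R$ have leading terms $d\,u_j^m$ and $d'u_j^{m'}$, then by
(\ref{ore}) the coefficient of $u_j^{m+m'}$ in their product is $dd'$ or
$d\,\overline{d'}$. It is nonzero, so $R$ is a domain. Every element of $D_j$
is brought into $R$ by multiplication by a nonzero element of the central
subring $E_{j-1}[t_j]$. Thus $D_j$ is a domain as well. Being finite
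dimensional over $E_j$, it is a division ring. So is $D$.

An iterated Ore extension of a division ring by derivations is a noetherian
domain, and for $r=1$ it is a principal left and right ideal domain
\cite[Theorem 1.2.9]{MR}.

It remains to prove simplicity. In a nonzero ideal of $A$ choose a nonzero
element whose leading exponent $a$ with respect to $\prec$ is minimal. Since
$D$ is a division ring, we may take it in the form
$P=x^a+\sum_{c\prec a}d_cx^c$. For any $b$ the element $Pv_b-v_bP$ lies in the
ideal and involves only exponents preceding $a$, so it vanishes. Suppose that
$a\ne0$. The coefficient of $x^0$ gives
\[
v_{a+b}=v_bd_0-\sum_{c\prec a}d_c\,v_{c+b}.
\]
For large $|b|$ the right hand side belongs to the $F$-subalgebra generated by
the $u_j$ that precede $v_{a+b}$. This contradicts the independence of the
products (\ref{basis}). Hence $a=0$ and $P=1$. \eop

Condition (\ref{gen}) restricts only how early a given element of $F$ may
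occur among the $\beta_s$. We use this freedom in the next section.

\section{Construction of the algebras of prescribed growth}

We first describe the admissible growth functions. Let
$\sigma:[1,\infty)\to[1,\infty)$ be a function such that
\begin{equation}\label{sigma}
\sigma(1)=1,\qquad \sigma(t)\ \text{is nondecreasing},\qquad
\sigma(t)/t\ \text{is nonincreasing}.
\end{equation}
Such a function is continuous. Put $\varphi(t)=t^r\sigma(t)$. Then
$t\mapsto t\varphi(t)$ is an increasing bijection of $[1,\infty)$, and we
define $\psi$ by
\begin{equation}\label{psi}
\psi(n)=\varphi(t),\qquad\text{where }\ t\varphi(t)=n .
\end{equation}
For example, if $r\le d\le r+1$ and $\sigma(t)=t^{d-r}$, then
$\psi(n)=n^{d/(d+1)}$.

We write $f\asymp g$ if $f/g$ stays between two positive constants. Since
$\psi(n)/n=1/t$ is decreasing, we have $\psi(n)\le\psi(Cn)\le C\psi(n)$ for
$C\ge1$. Hence the property $\log\gamma(n)\asymp\psi(n)$ does not depend on
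the generating subspace.

Now let $k$ be countable. We choose the data (\ref{data}) as follows. If
$\sigma$ is unbounded, put
\[
I=J=\{1\}\cup\{j\ge2:\ \lfloor\sigma(j)\rfloor>\lfloor\sigma(j-1)\rfloor\}.
\]
By (\ref{sigma}) we have $\sigma(j)-\sigma(j-1)\le\sigma(j-1)/(j-1)\le1$, and
therefore
\begin{equation}\label{J}
\#\{j\in J:\ j\le m\}=\lfloor\sigma(m)\rfloor,\qquad m=1,2,\ldots
\end{equation}
If $\sigma$ is bounded, put $I=\{1,2,\ldots\}$ and $J=\emptyset$. In both
cases $I$ is infinite. Introduce the fields of rational functions in
independent variables
\begin{equation}\label{KF}
K=k(y_{j,c}:\ j\in J,\ c\in\NN^r),\qquad F=K(\lambda_a,\mu_a:\ a\in\NN^r),
\end{equation}
with the derivations $\delta_i(y_{j,c})=y_{j,c+e_i}$,
$\delta_i(\lambda_a)=\delta_i(\mu_a)=0$.

The field $F$ is countable, so we can list its elements as $g_1,g_2,\ldots$
It is the union of the increasing subfields
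$F_j=K(\lambda_c,\mu_c:|c|\le j)$. Choose $j_1<j_2<\cdots$ in $I$ with
$g_m\in F_{j_m}$, and set
\begin{equation}\label{beta}
\beta_{2je_1}=y_{j,0}\quad(j\in J),\qquad
\beta_{(2j_m+1)e_1}=g_m\quad(m\ge1).
\end{equation}
All other $\beta_s$ are zero.

\begin{te}\label{main}
(i) Let $k$ be a countable field, let $r\ge1$, and let $\sigma$ satisfy
(\ref{sigma}). The algebra $A$ defined by the data (\ref{KF}), (\ref{beta}) is
a simple noetherian domain. It is generated over $k$, and even as a ring, by
the $r+2$ elements $x_1,\ldots,x_r,v_0,w_0$. Its growth function over $k$
satisfies
\[
\log\gamma(n)\asymp\psi(n).
\]
For $r=1$ it is a principal left and right ideal domain.

\noindent(ii) Let $k$ be a field of any cardinality which is purely
transcendental of infinite degree over a subfield. For every $r\ge1$ there is
a finitely generated $k$-algebra which is a simple noetherian domain and
satisfies $\log\gamma(n)\asymp n^{r/(r+1)}$.
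\end{te}
{\it Proof.} In case (ii) we can write $k=K(\lambda_a,\mu_a:a\in\NN^r)$ with
$\lambda_a,\mu_a$ algebraically independent over a subfield $K$. We take
$F=k$, with zero derivations and with $\beta_s=0$ for all $s$, and we put
$\sigma=1$. In both cases the data are generic, so Proposition \ref{noeth}
applies. We treat generation and growth in the two cases together.

Let $V$ be the $k$-span of $1,x_1,\ldots,x_r,v_0,w_0$. We introduce the
following {\it letters}, each of which stands for an element of $A$ and has a
weight:
\begin{equation}\label{letters}
\begin{array}{c|c|c|c|c}
\text{letter}&\lambda_a,\ \mu_a&\beta_{s,c}=\delta^c(\beta_s)&v_a,\ w_a&x_i\\
\hline
\text{weight}&2|a|+2&|s|+|c|+2&|a|+1&1
\end{array}
\end{equation}
A letter $\beta_{s,c}$ is included only if $\delta^c(\beta_s)\ne0$. Distinct
letters may stand for the same element.

A letter of weight $m$ lies in $V^m$. Indeed, $v_a=\delta^a(v_0)$ and
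$w_a=\delta^a(w_0)$ are iterated commutators with the $x_i$, and
\[
\lambda_a=\pm v_a^2,\qquad\mu_a=\pm w_a^2,\qquad
\beta_{s,c}=\delta^c([v_0,w_s]_+).
\]
In case (i) every element of $F$ occurs among the $\beta_s$, and in case (ii)
we have $F=k$. This proves the assertions about generators.

{\it The upper bound.} Order the letters so that those of the first two
columns of (\ref{letters}) come first, then $u_1,u_2,\ldots$, and then the
$x_i$. For any two letters $z,z'$ we have $zz'=\pm z'z+\rho$, where $\rho$ is
an integer combination of single letters whose weight is the sum of the
weights of $z$ and $z'$. For two generators of $D$ this is the content of
(\ref{r1})--(\ref{r3}). For $x_i$ and a letter $z$ from $D$ it holds because
$\delta_i(z)$ is zero or a letter of weight greater by one. All other pairs
commute. By induction on the length of a word, and then on the number of its
inversions, every word of weight at most $n$ is a linear combination of
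ordered words of weight at most $n$. Hence $\dim_kV^n$ does not exceed the
number of commutative monomials of weight at most $n$ in the letters.

Let us count the letters of weight at most $t$. There are $O(t^r)$ of them
apart from the $\beta_{s,c}$. If $\sigma$ is unbounded, then by (\ref{J}) and
(\ref{beta}) there are at most $2\sigma(t)$ nonzero $\beta_s$ with $|s|\le t$,
and each contributes $O(t^r)$ letters. If $\sigma$ is bounded, the derivations
vanish on $F$, so only $c=0$ occurs and there are at most $t$ letters
$\beta_{s,c}$. In all cases the total is $O(\varphi(t))$.

{\it The lower bound.} We exhibit a set $Z$ of letters whose ordered
squarefree products are linearly independent over $k$, and which for large $t$
contains at least $\varepsilon\varphi(t)$ letters of weight at most $t$, with
$\varepsilon>0$ fixed. If $\sigma$ is bounded, the set $Z=\{v_a\}$ has these
properties by (\ref{basis}).

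If $\sigma$ is unbounded, let $Z$ consist of the letters
$\beta_{2je_1,c}=y_{j,c}$, $j\in J$. They are algebraically independent over
$k$. For $t\ge8$ put $m=\lfloor t/4\rfloor\ge t/8$. The letters $y_{j,c}$ with
$j\le m$ and $|c|\le m$ have weight at most $3m+2\le t$. By (\ref{J}) and
(\ref{sigma}) their number is
\[
\lfloor\sigma(m)\rfloor\binom{m+r}{r}\ \ge\ \frac{\varphi(m)}{2\,r!}\ \ge\
\frac{\varphi(t)}{2\,r!\,8^{r+1}} .
\]

In either case $\dim_kV^n$ is at least the number of squarefree monomials of
weight at most $n$ in the letters of $Z$. Both estimates for $\log\gamma(n)$
now follow from the next lemma. \eop

\begin{lem}\label{count}
Let $Z$ be a set of letters with weights ${\rm wt}(z)\ge1$, and let $N(t)$ be
the number of letters of weight at most $t$.

\noindent(i) If $N(t)\le C\varphi(t)$ for all $t\ge1$, then the number of
commutative monomials of weight at most $n$ is at most $\exp(C'\psi(n))$ for
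some constant $C'$.

\noindent(ii) If $N(t)\ge\varepsilon\varphi(t)$ for large $t$, where
$\varepsilon>0$, then for large $n$ the number of squarefree monomials of
weight at most $n$ is at least $\exp(\varepsilon'\psi(n))$ for some constant
$\varepsilon'>0$.
\end{lem}
{\it Proof.} Define $t$ by $t\varphi(t)=n$, so that
$\psi(n)=\varphi(t)=n/t$.

(i) Summing $\exp((n-{\rm wt}(M))/t)$ over all monomials $M$, we see that the
number in question is at most
\[
e^{n/t}\prod_{z\in Z}\big(1-e^{-{\rm wt}(z)/t}\big)^{-1}.
\]
Since $-\log(1-e^{-\xi})=\int_\xi^\infty(e^\eta-1)^{-1}d\eta$, the logarithm
of this expression equals
\begin{equation}\label{int}
\varphi(t)+\int_0^\infty\frac{N(t\eta)}{e^\eta-1}\,d\eta .
\end{equation}
If $t\eta<1$, then $N(t\eta)=0$. If $t\eta\ge1$, then (\ref{sigma}) gives
$N(t\eta)\le C\varphi(t)(\eta^r+\eta^{r+1})$. As $r\ge1$, the function
$(\eta^r+\eta^{r+1})/(e^\eta-1)$ is integrable on $(0,\infty)$. Hence
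(\ref{int}) is at most $C'\varphi(t)$.

(ii) We may assume $\varepsilon\le1$. Choose
$m=\lfloor\varepsilon\varphi(t)\rfloor$ letters of weight at most $t$. All
$2^m$ squarefree monomials in these letters have weight at most $mt\le n$.
\eop

For every $\sigma$ satisfying (\ref{sigma}) one has
$n^{r/(r+1)}\le\psi(n)\le n^{(r+1)/(r+2)}$. So all the algebras of Theorem
\ref{main} have intermediate growth. Particular choices of $\sigma$ give the
following statement.

\begin{cor}
Let $k$ be a countable field.

\noindent(i) For every real $\alpha$ with $1/2\le\alpha<1$ there is a finitely
generated simple noetherian domain over $k$ with
$\log\gamma(n)\asymp n^\alpha$. For $\alpha\le2/3$ it can be chosen to be a
principal left and right ideal domain with three generators.

\noindent(ii) There is a simple principal left and right ideal domain over $k$
with three generators such that
\[
\liminf_{n\to\infty}\frac{\log\log\gamma(n)}{\log n}=\frac12,\qquad
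\limsup_{n\to\infty}\frac{\log\log\gamma(n)}{\log n}=\frac23 .
\]
\end{cor}
{\it Proof.} (i) Put $d=\alpha/(1-\alpha)\ge1$. Choose $r\ge1$ with
$r\le d\le r+1$, taking $r=1$ if $d\le2$, and let $\sigma(t)=t^{d-r}$.

(ii) Take $r=1$, and let $\sigma$ be continuous and alternately constant and
proportional to $t$ on successive intervals. If the intervals are long enough,
$\theta(t)=\log\sigma(t)/\log t$ has lower limit $0$ and upper limit $1$. It
remains to note that $\log\psi(n)/\log n=(1+\theta(t))/(2+\theta(t))$ for
$n=t\varphi(t)$. \eop

Let us comment on the form of the relations (\ref{r1})--(\ref{r3}). A general
derivation of a Clifford algebra gives no control of the growth. A derivation
that acts linearly on the generators does: the anticommutators of the
generators lie in $F$, so the list (\ref{letters}) is closed under brackets
and has polynomial size. The price is that the quadratic form must be
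invariant under the shifts (\ref{shift}). On the span of the $v_a$ we take an
invariant form of Hankel type. Each new diagonal entry of its matrix is a new
variable, and this is all that the proof of Proposition \ref{noeth} needs. The
second family $w_a$ is introduced in order to have the mixed coefficients
$\beta_s$, which never occur on the diagonal.

\section{Minimal growth and the role of the ground field}

The exponent $1/2$ cannot be lowered by a different choice of the division
algebra or of the derivations, as long as the division algebra is locally
finite dimensional, but not finite dimensional, over a central subfield.

\begin{prop}
Let $\Delta$ be a division algebra over $k$ with commuting $k$-linear
derivations $\delta_1,\ldots,\delta_r$, and let $E\supset k$ be a central
subfield stable under them. Suppose that $\dim_E\Delta=\infty$ and that every
finite subset of $\Delta$ generates a finite dimensional $E$-algebra. If
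$\Delta[x_1,\ldots,x_r;\delta_1,\ldots,\delta_r]$ is finitely generated over
$k$, then its growth function satisfies
$\gamma(n)\ge\exp(\varepsilon\sqrt n)$ for some $\varepsilon>0$ and all large
$n$.
\end{prop}
{\it Proof.} We may assume that $V$ is spanned by $1$, the $x_i$ and a finite
set $X\subset\Delta$. Let $\Delta_m$ be the $E$-algebra generated by the sets
$\delta^c(X)$ with $|c|\le m$. It is a finite dimensional domain over $E$,
hence a division ring, and $\delta_i(\Delta_m)\subset\Delta_{m+1}$. If
$\Delta_m=\Delta_{m+1}$, then $\bigoplus_a\Delta_mx^a$ is a subalgebra
containing $V$. This forces $\Delta_m=\Delta$, which is impossible.

So for every $m\ge1$ there is an element $z_m\in\delta^c(X)$, with $|c|=m$,
that does not lie in $\Delta_{m-1}$. It belongs to $V^{m+1}$. A relation
$P+Qz_m=0$ with $P,Q\in\Delta_{m-1}$ implies $P=Q=0$. By induction, the $2^m$
ordered squarefree products of $z_1,\ldots,z_m$ are linearly independent over
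$k$. They all lie in $V^{m(m+3)/2}$. \eop

Some restriction on $k$ is also inherent in the method. If $k$ is uncountable,
every division subalgebra of a finitely generated $k$-algebra is algebraic
over $k$ \cite{Am}. Indeed, for a transcendental element $z$ the inverses
$(z-\kappa)^{-1}$, $\kappa\in k$, are linearly independent, while the algebra
has countable dimension. Thus the variables $\lambda_a,\mu_a$ cannot be
transcendental over $k$, and this is why part (ii) of Theorem \ref{main} takes
them inside $k$. If $k$ is moreover algebraically closed, the only division
subalgebra is $k$ itself. Whether a finitely generated noetherian
$\CC$-algebra can have intermediate growth is therefore not decided here.
Neither are the corresponding questions for finitely presented algebras and
for connected graded algebras.

\end{document}
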